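\documentclass[11pt]{article}

\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\ED}{\mathrm{ED}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Nearly Optimal Reductions \\ in Fine-grained Hardness of Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Suppose that the exact inner product (IP) problem in dimension $c\log N$ has no $N^{2-\epsilon}$-time algorithm. Abboud and Ron-Zewi (ICALP 2024) showed that bichromatic closest pair then has no $(1+\delta)$-approximation in time $N^{2-2\epsilon}$, where $\delta=(\epsilon/c)^2/\polylog(c/\epsilon)$. Their bound holds for both Euclidean distance and edit distance. We improve it for both metrics, and show that the new bounds are nearly the best that \emph{oblivious} reductions can give. This class of reductions contains theirs and those that preceded it.

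For Euclidean distance, we lower the polylogarithmic loss from $\log^{12-o(1)}(c/\epsilon)$ to $\log^{4+o(1)}(c/\epsilon)$, and we prove unconditionally that every oblivious reduction has $\delta=O((\epsilon/c)^2)$.

For edit distance, we remove the dependence on $\epsilon$ and $c$ altogether. Under the IP assumption, or the Orthogonal Vectors Conjecture, every approximation factor below $3$ requires time $N^{2-o(1)}$, even for binary strings of logarithmic length. No oblivious reduction gives a factor above $3$. For furthest pair the same hardness holds, and it is matched by a near-linear time algorithm. The main step is to show that every finite metric space embeds into binary edit distance with distortion arbitrarily close to $1$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many problems ask for the best pair among $N$ objects, and for many of them no known algorithm is much faster than trying all pairs. Fine-grained complexity explains this by reductions from a few problems that are conjectured to need quadratic time.

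One such problem is \emph{inner product} (IP). Its input consists of two sets $A,B\subseteq\{0,1\}^d$ of size $N$ and an integer $\sigma$, and the question is whether $\ip ab=\sigma$ for some $a\in A$ and $b\in B$. The \emph{IP assumption} says that for every $\epsilon>0$ there is a constant $c=c(\epsilon)$ for which this problem has no $O(N^{2-\epsilon})$-time algorithm in dimension $d=c\log N$. An algorithm of Alman and Williams \cite{AW15} forces $c\gtrapprox 1/\epsilon$.\footnote{The symbols $\approx$ and $\gtrapprox$ suppress polylogarithmic factors.} The same assertion for $\sigma=0$ is the \emph{Orthogonal Vectors Conjecture} (OVC). It clearly implies the IP assumption, and the two are in fact equivalent \cite{CW19}. Both follow from the Strong Exponential Time Hypothesis \cite{Wil05}. Refutations of that hypothesis were announced in October 2026, but OVC remains open; see the account in \cite{Chu26}.

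Our subject is the (bichromatic) \emph{closest pair} problem (CP), which asks for the smallest distance between a point of $A$ and a point of $B$. Under OVC, solving it exactly takes time $N^{2-o(1)}$ already in the Hamming metric \cite{AW15}.

\subsection{Fine-grained hardness of approximation}

Approximation makes the problem easier, at least in some metrics. Alman, Chan, and Williams \cite{ACW16}, improving on Valiant \cite{Val15}, compute a $(1+\delta)$-approximation to Euclidean CP in time $N^{2-\epsilon}$ with $\delta\approx\epsilon^3$.

Building on the distributed PCPs of \cite{ARW17}, Rubinstein \cite{Rub18} proved under OVC that $\epsilon$ must tend to zero with $\delta$. His reduction rules out time $N^{2-2\epsilon}$ for a $\delta$ that is exponentially small in $c/\epsilon$. Chen and Williams \cite{CW19} reached $\delta\approx(\epsilon/c)^6$, starting from IP. The best bound we know of is that of Abboud and Ron-Zewi \cite{ARZ24}, who obtained $\delta\approx(\epsilon/c)^2$. With the logarithms written out, their proof gives
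\[
\delta=(\epsilon/c)^2\big/\log^{12-o(1)}(c/\epsilon).
\]
For $c\approx 1/\epsilon$ this is $\delta\approx\epsilon^4$. They asked for the exact dependence of $\delta$ on $\epsilon$, and noted that a reduction with $\delta\approx\epsilon/c$ would yield a faster algorithm for IP.

Hardness for edit distance is derived in \cite{Rub18,ARZ24} by embedding the Hamming metric. It therefore comes with the same factor $1+\delta$, which tends to $1$ as $\epsilon\to0$. To our knowledge, no fixed factor above $1$ was known to require time $N^{2-o(1)}$ for edit distance. Much larger factors are known for maximizing the length of a longest common subsequence \cite{ARW17,CGLRR19}. However, a multiplicative gap in that length need not give a constant gap in edit distance.

\subsection{Our results}

Our first result sharpens the main theorem of \cite{ARZ24}.

\begin{thm}[Euclidean distance]\label{thm:euclid}
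Let $0<\epsilon\le 1/2$ and $c\ge1$, and put $\lambda:=\log(4c/\epsilon)$. Suppose that IP in dimension $c\log N$ has no $O(N^{2-\epsilon})$-time algorithm. Then for some
\[
\delta=\Omega\left(\frac{(\epsilon/c)^2}{(\lambda\log\lambda)^4}\right),
\]
Euclidean CP has no $O(N^{2-2\epsilon})$-time $(1+\delta)$-approximation, even on binary vectors of dimension $O_{c,\epsilon}(\log N)$.
\end{thm}

The gain here is only polylogarithmic, and our second result shows that this is unavoidable for reductions of the known kind. The reductions of \cite{Rub18,CW19,ARZ24}, and ours, are \emph{oblivious}. They produce a list of CP instances, each by applying one fixed map to the vectors of $A$ and another to the vectors of $B$. Every solution becomes a close pair in some instance, and every non-solution is far in all of them. The \emph{overhead} of such a reduction is the factor by which it multiplies the number of pairs (see Definition \ref{def:oblivious}). It must be $N^{O(\epsilon)}$ if a saving of $N^{2\epsilon}$ is to survive.

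\begin{thm}[Limits of oblivious reductions]\label{thm:barrier}
Fix $\epsilon>0$ and $c\ge1$, and let $N$ be large. An oblivious reduction with overhead $N^{O(\epsilon)}$ from IP in dimension $c\log N$ to Euclidean CP has gap at most $1+O((\epsilon/c)^2)$. An oblivious reduction from IP to CP in any metric space has gap at most $3$.
\end{thm}

Thus the optimal exponent of $\epsilon/c$ for oblivious reductions is exactly $2$. They cannot give $\delta\approx\epsilon/c$, and they cannot match the $\epsilon^3$ of \cite{ACW16}. We do not close the gap between $\epsilon^3$ and $\epsilon^4$. Doing so from the hardness side, starting from IP, would take a different kind of reduction, for example one that adapts its maps to the input or tolerates false positives.

For edit distance the situation is very different. Our strongest result raises the hardness factor from $1+\delta$ to the limit $3$ allowed by Theorem \ref{thm:barrier}, for all $\epsilon$ at once.

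\begin{thm}[Edit distance]\label{thm:edit}
Suppose that the IP assumption holds. Then for all $\epsilon,\gamma\in(0,1)$ there is a constant $C$ such that CP in edit distance, on binary strings of length at most $C\log N$, has no $O(N^{2-\epsilon})$-time $(3-\gamma)$-approximation.
\end{thm}

The factor $3-\gamma$ also holds for nearest neighbor search and for furthest pair. For the monochromatic versions of closest and furthest pair we get $2-\gamma$. Both bounds for furthest pair are tight, since the factors $3$ and $2$ are achievable in near-linear time (see Section \ref{sec:apps}).

\subsection{Proof overview}

\paragraph{Reductions from MA protocols \cite{ARW17,Rub18,CW19,ARZ24}:}
The starting point is the Merlin--Arthur (MA) protocol of Aaronson and Wigderson \cite{AW09}. The vectors $a,b$ are arranged as matrices with $T$ columns, and each column is encoded with an error-correcting code. Merlin announces the inner products of corresponding rows. If products of codewords also form a good code, then a false claim about $\ip ab$ forces him to lie on many rows. The reduction creates one instance for each message of Merlin, which is affordable when $T\approx c/\epsilon$.

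Rubinstein made the field size constant by using algebraic-geometry codes. Chen and Williams turned each lie into a gap by squaring the error, which costs a factor $T^2q^4$ for entries of size $q$. Abboud and Ron-Zewi brought $q$ down to $O(\log^2T)$ by working modulo several small primes, following an idea of Chen \cite{Che20}.

\paragraph{Euclidean distance:}
Theorem \ref{thm:euclid} comes from a small change to the protocol of \cite{ARZ24}. We write field elements in binary, and let Merlin announce an inner product for every pair of bit positions. The factor $q^4$ is then replaced by a power of $\log q$.

For Theorem \ref{thm:barrier}, we use a Gaussian kernel to turn distances into inner products of unit vectors. A Chebyshev polynomial of degree $k$ then amplifies the gap to $2^{\Omega(k\sqrt\delta)}$, as in the algorithms of \cite{Val15,ACW16}. When $k$ is a small multiple of $d$, the result is still almost uncorrelated with the parity of $\ip ab$. So one instance can accept only about a $2^{-\Omega(d\sqrt\delta)}$ fraction of its pairs. The plan of amplifying a proof system and then applying a discrepancy bound follows Klauck \cite{Kla11}. The bound of $3$ extends an observation of Rubinstein \cite{Rub18} about the triangle inequality, from gadget reductions to reductions that use Merlin.

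\paragraph{Edit distance:}
The squaring step is needed because Euclidean space cannot express the test on a row with a constant gap. We show that edit distance can express \emph{any} finite test with gap almost $3$, because it contains every finite metric space $(V,\rho)$ almost isometrically.

Give each edge of the complete graph on $V$ its length under $\rho$. Then $\rho(u,v)$ is the least weight of an edge set whose odd-degree vertices are exactly $u$ and $v$. So $\rho$ is a Hamming distance between cosets of a linear space. This is a binary form of the classical description of transportation cost as a quotient of $\ell_1$. We encode $v$ by a long list of elements of its coset. The list is ordered so that, for each $u$, a suitable shift puts almost every entry opposite a nearest entry in the list of $u$. The shift is paid for only once, and its cost is negligible. No alignment does better, since \emph{every} pair of entries is at distance at least $\rho(u,v)$.

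Quotients of the Hamming cube and the low cost of shifts were used in \cite{KN06,KR09} to prove lower bounds for embeddings into $\ell_1$. To concatenate our encodings we use the self-matching property of Haeupler and Shahrasbi \cite{HS17}.

\paragraph{Paper organization.}
Section \ref{sec:prelim} contains definitions and the results we quote. Section \ref{sec:ma} gives the MA protocol used by both reductions. Sections \ref{sec:euclid}, \ref{sec:barrier}, and \ref{sec:edit} prove Theorems \ref{thm:euclid}, \ref{thm:barrier}, and \ref{thm:edit}, respectively. Section \ref{sec:apps} treats related problems.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and $[n]:=\{1,\ldots,n\}$. We write $a(i)$ for the $i$-th entry of a vector, $a\star b$ for the entrywise product, and $\Delta(a,b)$ for the Hamming distance. The rows and columns of a matrix $a$ are $\row_i(a)$ and $\col_j(a)$.

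The \textsf{edit distance} $\ED(x,y)$ is the least number of insertions, deletions, and substitutions that turn $x$ into $y$. We use its usual description by alignments. In particular, $\ED(x_1\cdots x_n,y)$ is the minimum of $\sum_i\ED(x_i,y_i)$ over all ways of cutting $y$ into consecutive, possibly empty, substrings $y_1,\ldots,y_n$.

\subsection{Problems in fine-grained complexity}

\begin{defn}[Inner Product]
An instance of $\IP_{N,d}$ consists of sets $A,B\subseteq\{0,1\}^d$ of size $N$ and a target $\sigma\in\{0,\ldots,d\}$. A \textsf{solution} is a pair $(a,b)\in A\times B$ with $\ip ab=\sigma$. The task is to decide whether a solution exists.
\end{defn}

\begin{defn}[Closest and Furthest Pair]
Given sets $A,B$ of $N$ points in a metric space, \textsf{closest pair} (CP) asks for the minimum of $\dist(a,b)$ over $A\times B$, and \textsf{furthest pair} (FP) asks for the maximum. In the \textsf{monochromatic} versions there is a single set, and the optimum is over pairs of distinct points. If the optimum is $v$, an \textsf{$\alpha$-approximation} is a number in $[v,\alpha v]$ for CP, and in $[v/\alpha,v]$ for FP.
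\end{defn}

Our reductions are deterministic. They apply to bounded-error randomized algorithms as well, provided that the assumption does. In that case each call is repeated $O(\log N)$ times and the median answer is used.

\subsection{Error-correcting codes and hitters}

A linear code $C:\F^k\to\F^n$ has \textsf{rate} $k/n$. It has \textsf{relative distance} at least $\beta$ if distinct codewords differ in at least $\beta n$ positions. It is \textsf{systematic} if $C(x)$ always begins with $x$. We use the following algebraic-geometry codes, in the same form as \cite{ARZ24}.

\begin{thm}[\cite{SAKSD01}; \cite{Rub18}, Theorem 2.4]\label{thm:ag}
For every sufficiently large prime $p$ and every $k$, there are systematic linear codes $C$ and $C_\star$ over $\F_{p^2}$, of rate and relative distance at least $0.1$, such that $C$ has message length $k$ and $C(x)\star C(y)$ is a codeword of $C_\star$ for all $x,y$. For fixed $p$, their generating matrices can be computed in time $\poly(k)$.
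\end{thm}

To reduce the soundness error we use the standard hitting property of walks on a constant-degree expander.

\begin{lem}[\cite{AKS87}; see \cite{Vad12}, Chapter 4]\label{lem:hitter}
For every $\eta>0$ there are constants $h$ and $C_0$ with the following property. Given $n$, one can compute in time $\poly(n)$ a nonempty list of at most $C_0n$ tuples in $[n]^h$ such that, for every $Z\subseteq[n]$ with $|Z|\ge n/200$, at most an $\eta$-fraction of the tuples have no entry in $Z$.
\end{lem}

\section{MA protocol for IP over the binary alphabet}\label{sec:ma}

In the protocol of this section, Alice holds $a$, Bob holds $b$, Merlin sends a message $m$, and then a public random index $r$ is drawn. It is the protocol of \cite[Section 3]{ARZ24}, with field elements expanded into bits.

\begin{thm}\label{thm:ma}
For every sufficiently large integer $T$ there is $w=O(\log\log T)$ such that the following holds for every multiple $d$ of $T$ and every $\sigma\in\{0,\ldots,d\}$. There are integers
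\[
L=O\left(\tfrac dT\cdot\log^2T\cdot\log\log T\right),\qquad n=O\left(\tfrac dT\cdot\log T\right),
\]
and a set of \textsf{valid} messages $m\in\{0,1\}^L$. For each $r\in[n]$, a vector $a\in\{0,1\}^d$ determines a matrix $a_r\in\{0,1\}^{w\times T}$, and a valid message $m$ determines a matrix $m_r\in\{0,\ldots,T\}^{w\times w}$. With matrix products taken over the integers, these satisfy:
\begin{itemize}
\item (Completeness) If $\ip ab=\sigma$, then some valid $m$ has $a_rb_r^\top=m_r$ for all $r$.
\item (Soundness) If $\ip ab\ne\sigma$, then every valid $m$ has $a_rb_r^\top\ne m_r$ for at least $n/200$ indices $r$.
\item (Distance) If $a\ne a'$, then $a_r\ne a'_r$ for at least $n/10$ indices $r$.
\end{itemize}
For fixed $T$, validity can be tested and all the matrices can be computed in time $\poly(d)$.
\end{thm}

Let $k:=d/T$. By the prime number theorem, the interval $[\log T,4\log T]$ contains a set $\mathcal P$ of $2\lceil\log T/\log\log T\rceil$ primes. A nonzero integer of absolute value at most $T$ is divisible by at most $\log T/\log\log T$ of them, and so by at most half.

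For $p\in\mathcal P$, let $C^{(p)},C^{(p)}_\star$ be the codes of Theorem \ref{thm:ag} for message length $k$, and let $n_p\in[k,10k]$ be their block length. Put $w:=2\lceil\log(4\log T)\rceil$. Fix a basis $1,\xi$ of $\F_{p^2}$ over $\F_p$, and let the column vector $z_p\in\F_{p^2}^w$ list the elements $2^j$ and $2^j\xi$ for $0\le j<w/2$. Writing the two coordinates of $x\in\F_{p^2}$ in binary gives a vector $\mathrm{bits}(x)\in\{0,1\}^w$ with $z_p^\top\mathrm{bits}(x)=x$.

The indices $r$ are the pairs $(p,i)$ with $p\in\mathcal P$ and $i\in[n_p]$. Their number $n$ is at most $10k|\mathcal P|$. View $a$ as a $k\times T$ matrix, and let $a^{(p)}$ be the $n_p\times T$ matrix whose columns are the encodings under $C^{(p)}$ of the columns of $a$. For $r=(p,i)$, the $j$-th column of $a_r$ is $\mathrm{bits}(a^{(p)}(i,j))$. Thus $z_p^\top a_r=\row_i(a^{(p)})$.

\paragraph{The protocol:}
Merlin sends a vector $s\in\{0,\ldots,T\}^k$ and a matrix $m_r\in\{0,\ldots,T\}^{w\times w}$ for every $r$. This takes $(k+nw^2)\lceil\log(T+1)\rceil=O(k\log^2T\log\log T)$ bits. For $p\in\mathcal P$, define the word $y_p\in\F_{p^2}^{n_p}$ by $y_p(i):=z_p^\top m_{(p,i)}z_p$. The message is valid if:
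\begin{enumerate}
\item $\sum_is(i)=\sigma$.
\item For every $p\in\mathcal P$, the word $y_p$ is a codeword of $C_\star^{(p)}$, and its first $k$ entries equal $s$ modulo $p$.
\end{enumerate}

\paragraph{Completeness:}
For any $a,b$, consider the truthful message, given by $s^*(i):=\ip{\row_i(a)}{\row_i(b)}$ and $m^*_r:=a_rb_r^\top$. Its words satisfy $y^*_p(i)=\ip{\row_i(a^{(p)})}{\row_i(b^{(p)})}$ over $\F_{p^2}$, that is,
\[
y_p^*=\sum_{j=1}^T\col_j(a^{(p)})\star\col_j(b^{(p)}).
\]
This is a codeword of $C^{(p)}_\star$. Since $C^{(p)}$ is systematic, it begins with $s^*$ modulo $p$. So the truthful message always meets the second condition. As $\sum_is^*(i)=\ip ab$, it is valid when $\ip ab=\sigma$.

\paragraph{Soundness:}
Let $\ip ab\ne\sigma$, and let the message be valid. Then $s(i)\ne s^*(i)$ for some $i$. The difference is at most $T$ in absolute value, so it is nonzero modulo at least half of the primes in $\mathcal P$. For each such prime, $y_p$ and $y_p^*$ are distinct codewords of $C_\star^{(p)}$, and so they differ in at least $0.1k$ positions. Each of these positions gives an index $r$ with $m_r\ne m_r^*$. In total there are at least $0.05k|\mathcal P|\ge n/200$ such indices.

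\paragraph{Distance:}
If $a\ne a'$, then they differ in some column. For each $p$, the encodings of this column differ in at least $0.1n_p$ positions, and the map $\mathrm{bits}$ is injective. This completes the proof of Theorem \ref{thm:ma}.

\section{From IP to Euclidean closest pair}\label{sec:euclid}

In this section we prove Theorem \ref{thm:euclid}. We use the squaring idea of \cite{CW19}, in a form that leads directly to Hamming distance.

\begin{lem}\label{lem:enc}
For every $s\in\{0,\ldots,T\}$ there are explicit injective maps $f_s,g_s:\{0,1\}^T\to\{0,1\}^{9T^2}$ and an integer $\Gamma_s\in[T^2,3T^2]$ such that for all $x,y$,
\[
\Delta(f_s(x),g_s(y))=\Gamma_s+2(\ip xy-s)^2.
\]
\end{lem}

\begin{proof}
For bits $\alpha,\beta$, the Hamming distance between $(\alpha,1-\alpha,0)$ and $(\beta,0,1-\beta)$ is $2-2\alpha\beta$. If the second triple is complemented, the distance is $1+2\alpha\beta$.

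For each $j\in[T]$, take $2s$ copies of the first gadget with $\alpha=x(j)$ and $\beta=y(j)$. For each $(j,j')\in[T]^2$, take one copy of the second gadget with $\alpha=x(j)x(j')$ and $\beta=y(j)y(j')$. The copies with $j=j'$ make the maps injective. The total length is $6sT+3T^2$, and we pad with zeros to $9T^2$. The distance is $4sT-4s\ip xy+T^2+2\ip xy^2$, so the lemma holds with $\Gamma_s=T^2+4sT-2s^2$.
\end{proof}

\paragraph{The reduction:}
Let $A,B,\sigma$ be an instance of IP in dimension $c\log N$. Set
\[
T:=\lceil C_1\cdot(c/\epsilon)\cdot\lambda^2\log\lambda\rceil
\]
for a large absolute constant $C_1$. Pad the vectors with zeros so that their dimension $d\le2c\log N$ is a multiple of $T$, and apply Theorem \ref{thm:ma}.

Fix a valid message $m$. For each $r\in[n]$ and $u,v\in[w]$, let $s=m_r(u,v)$, and form the blocks $f_s(\row_u(a_r))$ and $g_s(\row_v(b_r))$. Concatenating over all $(r,u,v)$ gives binary vectors $a^m$ and $b^m$ of dimension $d':=9T^2w^2n=O_{c,\epsilon}(\log N)$. The instance for $m$ consists of $\{a^m:a\in A\}$ and $\{b^m:b\in B\}$.

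\paragraph{Correctness:}
Let $\Gamma(m):=\sum_{r,u,v}\Gamma_{m_r(u,v)}$, so that $0<\Gamma(m)\le3T^2w^2n$. By Lemma \ref{lem:enc},
\[
\Delta(a^m,b^m)=\Gamma(m)+2\sum_{r,u,v}\big((a_rb_r^\top)(u,v)-m_r(u,v)\big)^2.
\]
If $(a,b)$ is a solution, this equals $\Gamma(m)$ for some valid $m$. Otherwise, for every valid $m$ it is at least
\begin{equation}\label{eq:gap}
\Gamma(m)+\frac n{100}\ \ge\ \Gamma(m)\left(1+\frac1{300T^2w^2}\right).
\end{equation}
Put $\delta:=1/(900T^2w^2)$. The Euclidean distance between binary vectors is $\sqrt\Delta$, and $(1+\delta)^2<1+3\delta$. Hence a solution exists if and only if, for some valid $m$, a $(1+\delta)$-approximation to the instance for $m$ is at most $(1+\delta)\sqrt{\Gamma(m)}$.

\paragraph{Running time:}
We have $\log T=O(\lambda\log C_1)$ and $\log\log T=O(\log\lambda\cdot\log C_1)$. Therefore $L=O(C_1^{-1}\log^3C_1)\cdot\epsilon\log N$, which is at most $(\epsilon/2)\log N$ when $C_1$ is large. An $O(N^{2-2\epsilon})$-time approximation algorithm would thus solve IP in time
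\[
N^{\epsilon/2}\cdot(N+N^{2-2\epsilon})\cdot\polylog N=O(N^{2-\epsilon}).
\]

\paragraph{Approximation parameter:}
Since $w=O(\log\lambda)$, we get $1/\delta=O((c/\epsilon)^2\lambda^4\log^4\lambda)$. This proves Theorem \ref{thm:euclid}.

\section{Limits of oblivious reductions}\label{sec:barrier}

We now define the class of reductions in Theorem \ref{thm:barrier}. An instance is allowed to keep only some of the input vectors. There is no restriction on the dimension of the target space or on the time needed to compute the maps.

\begin{defn}[Oblivious reduction]\label{def:oblivious}
A \textsf{test} consists of sets $X,Y\subseteq\{0,1\}^d$, maps $f$ and $g$ from $X$ and $Y$ into a metric space, and a threshold $\tau>0$. It \textsf{accepts} $(a,b)\in X\times Y$ if $\dist(f(a),g(b))\le\tau$.

An \textsf{oblivious reduction} from IP in dimension $d$, with \textsf{gap} $\alpha>1$ and \textsf{overhead} $W$, specifies for every $\sigma$ a list of at most $2^{d/4}$ tests such that:
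\begin{itemize}
\item Every pair with $\ip ab=\sigma$ is accepted by some test.
\item In every test, each $(a,b)\in X\times Y$ with $\ip ab\ne\sigma$ has $\dist(f(a),g(b))\ge\alpha\tau$.
\item The sum of $|X||Y|$ over the tests is at most $W\cdot4^d$.
\end{itemize}
\end{defn}

On input $A,B$, a test produces the CP instance $f(A\cap X),\,g(B\cap Y)$. The bound on the number of tests is mild: for $d=c\log N$ and $c\ge8$, it allows at least $N^2$ of them. A reduction that enumerates Merlin's messages, such as ours, has one test per valid message, with $X=Y=\{0,1\}^d$ and $W\le2^L$.

Theorem \ref{thm:barrier} follows from the next lemma by substituting $d=c\log N$ and $W=N^{O(\epsilon)}$.

\begin{lem}\label{lem:barrier}
Let $d\ge60$, and consider an oblivious reduction with gap $1+\delta$ and overhead $W$. Then $\delta\le2$. If all tests map into Euclidean spaces, then also
\[
\min\{\delta,1\}\le\left(\frac{60\log\big(4(d+1)(W+1)\big)}{d}\right)^2.
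\]
\end{lem}

\begin{proof}
Fix a value $\sigma$ that is the inner product of at least $4^d/(d+1)$ pairs. The matrix $((-1)^{\ip ab})_{a,b}$ has spectral norm $2^{d/2}$. Applying this coordinate by coordinate and using Cauchy--Schwarz, we get that any unit vectors $(u_a)_{a\in X}$ and $(v_b)_{b\in Y}$ satisfy
\begin{equation}\label{eq:lindsey}
\Big|\sum_{a\in X,\,b\in Y}(-1)^{\ip ab}\ip{u_a}{v_b}\Big|\le2^{d/2}\sqrt{|X||Y|}\le2^{3d/2}.
\end{equation}

\emph{General metrics.} Suppose that $\delta>2$. Consider the bipartite graph of the pairs accepted by one test, and let $(a,b)$ be an edge. If $a'$ is a neighbor of $b$ and $b'$ is a neighbor of $a$, then $\dist(f(a'),g(b'))\le3\tau$, and so $\ip{a'}{b'}=\sigma$. Apply the first inequality of \eqref{eq:lindsey} to the two neighborhoods, with all the unit vectors equal. It gives $\deg(a)\deg(b)\le2^d$.

So every edge has an endpoint of degree at most $2^{d/2}$, and the test accepts at most $2^{3d/2+1}$ pairs. Summing over the tests gives $4^d/(d+1)\le2^{7d/4+1}$, which is false for $d\ge60$.

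\emph{Euclidean spaces.} Decreasing $\delta$ if needed, assume that $\delta\le1$. Fix a test, rescale it so that $\tau=1$, and put
\[
\kappa(a,b):=e^{-\|f(a)-g(b)\|^2},\qquad\theta:=e^{-(1+\delta)^2}\ge e^{-4}.
\]
Pairs with $\ip ab\ne\sigma$ have $0\le\kappa\le\theta$. Accepted pairs have $\kappa\ge e^{-1}\ge(1+2\delta)\theta$. For every integer $j\ge0$, the Gaussian kernel $e^{-j\|x-y\|^2}$ is positive semidefinite with unit diagonal. Hence $\kappa(a,b)^j=\ip{u_a}{v_b}$ for some unit vectors, and \eqref{eq:lindsey} applies to every power of $\kappa$.

Let $k:=\lfloor d/60\rfloor$, let $\mathsf T_k$ be the Chebyshev polynomial of degree $k$, and let $\Phi(z):=\mathsf T_k(z/\theta)^2$. Recall that $|\mathsf T_k|\le1$ on $[-1,1]$, and that $\mathsf T_k(z)\ge\frac12(z+\sqrt{z^2-1})^k$ for $z\ge1$. Thus $\Phi(\kappa)$ is nonnegative on all pairs, at most $1$ on pairs with $\ip ab\ne\sigma$, and at least $\frac14(1+2\sqrt\delta)^{2k}$ on accepted pairs.

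By the recurrence $\mathsf T_{k+1}=2z\mathsf T_k-\mathsf T_{k-1}$, the absolute values of the coefficients of $\mathsf T_k$ sum to at most $3^k$. For $\Phi$ this sum is therefore at most $(3e^4)^{2k}\le2^{15k}\le2^{d/4}$. By \eqref{eq:lindsey},
\[
\Big|\sum_{a\in X,\,b\in Y}(-1)^{\ip ab}\,\Phi(\kappa(a,b))\Big|\le2^{7d/4}.
\]
The sum of $\Phi(\kappa)$ over the pairs with $\ip ab\not\equiv\sigma\pmod 2$ is at most $|X||Y|$. So its sum over the remaining pairs, which include all accepted ones, is at most $|X||Y|+2^{7d/4}$. Summing over the at most $2^{d/4}$ tests, we obtain
\[
\frac{4^d}{d+1}\cdot\frac14(1+2\sqrt\delta)^{2k}\le(W+1)\cdot4^d.
\]
The lemma follows, since $1+2\sqrt\delta\ge2^{\sqrt\delta}$ and $2k\ge d/60$.
\end{proof}

\section{From IP to closest pair in edit distance}\label{sec:edit}

In this section we prove Theorem \ref{thm:edit}. We first embed a single finite metric space into edit distance, then a sum of copies of it, and finally combine this with the MA protocol.

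\subsection{Embedding a finite metric space}\label{sec:universal}

\begin{thm}\label{thm:universal}
Let $(V,\rho)$ be a finite metric space whose distances lie in $\{0,1,\ldots,K\}$, and let $\eta\in(0,1)$. There are an integer $M\ge1$ and binary strings $(S_v)_{v\in V}$ of equal length such that for all $u,v\in V$,
\[
M\cdot\rho(u,v)\le\ED(S_u,S_v)\le M\cdot(\rho(u,v)+\eta).
\]
\end{thm}

Scaling a metric and rounding its distances up preserves the triangle inequality. So the theorem implies that every finite metric space embeds into binary edit distance with distortion arbitrarily close to $1$. In the proof we assume that $|V|\ge2$.

\paragraph{The vectors:}
Let $e_0,\ldots,e_{E-1}$ be the two-element subsets of $V$, and write $\rho(e_j)$ for the distance between the two points of $e_j$. Let $R\ge2$ be an integer, to be chosen later, and let $M:=R^E$. For $0\le t<M$, let $H_t$ be the graph on $V$ that contains $e_j$ exactly when digit $j$ of $t$ in base $R$ is odd. For $v\in V$, the binary vector $F_v(t)$ consists of:
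\begin{itemize}
\item for each $j$, the \emph{edge bit} $\mathbf 1[e_j\in H_t]$, repeated $\rho(e_j)$ times;
\item for each $x\in V$, the \emph{vertex bit} $(\deg_{H_t}(x)+\mathbf 1[x=v])\bmod2$, repeated $K$ times.
\end{itemize}
Its length $k:=\sum_j\rho(e_j)+K|V|$ does not depend on $R$.

\begin{claim}\label{clm:vectors}
For all $u,v\in V$ and $0\le t,t'<M$, we have $\Delta(F_u(t),F_v(t'))\ge\rho(u,v)$. If $e_j=\{u,v\}$ and digit $j$ of $t$ is not $R-1$, then $\Delta(F_u(t),F_v(t+R^j))=\rho(u,v)$.
\end{claim}

\begin{proof}
For the first statement, assume that $u\ne v$. If some vertex bit differs, the distance is at least $K\ge\rho(u,v)$. Otherwise, the odd-degree vertices of the symmetric difference of $H_t$ and $H_{t'}$ are exactly $u$ and $v$. Every connected component of a graph has an even number of odd-degree vertices, so this symmetric difference contains a path from $u$ to $v$. By the triangle inequality, the edge bits of the path contribute at least $\rho(u,v)$.

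For the second statement, adding $R^j$ to $t$ causes no carry, so it toggles $e_j$ and no other edge. This flips the degree parities at $u$ and $v$, and replacing $\mathbf 1[x=u]$ by $\mathbf 1[x=v]$ flips the two vertex bits back. Only the $\rho(u,v)$ copies of the edge bit of $e_j$ change.
\end{proof}

\paragraph{The frames:}
Next we pad the vectors so that a cheap alignment must compare them coordinate by coordinate. For $1\le j\le(k+1)K$, the $j$-th \emph{marker} is the string $\mu_j:=0\,1^{j+1}\,0$. For $0\le q\le k$, let $U_q:=\mu_{qK+1}\cdots\mu_{qK+K}$. The \emph{frame} of $f\in\{0,1\}^k$ is
\[
G(f):=U_0\,f(1)\,U_1\,f(2)\,\cdots\,f(k)\,U_k.
\]
We call the symbols $f(q)$ its \emph{data bits}. All frames have the same length $P>\max\{K,k\}$, which does not depend on $R$. Also, $\Delta(G(f),G(g))=\Delta(f,g)$.

\begin{claim}\label{clm:frames}
Let $x=G(f_1)\cdots G(f_n)$ and $y=G(g_1)\cdots G(g_n)$. There are a set $I\subseteq[n]$ and a strictly increasing map $\pi:I\to[n]$ such that
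\[
\ED(x,y)\ge K\cdot(n-|I|)+\sum_{i\in I}\Delta(f_i,g_{\pi(i)}).
\]
\end{claim}

\begin{proof}
Cut $y$ into substrings $y_1,\ldots,y_n$ with $\ED(x,y)=\sum_i\ED(G(f_i),y_i)$, and let $I$ be the set of those $i$ with $\ED(G(f_i),y_i)<K$. Fix $i\in I$ and an optimal alignment of $G(f_i)$ with $y_i$.

Call a marker of $G(f_i)$ \emph{intact} if none of its symbols is deleted or substituted, and nothing is inserted between two of them. An operation damages at most one marker, and there are fewer than $K$ operations. So each $U_q$ contains an intact marker $\nu_q$, which is aligned with an identical substring of $y$.

Every data bit of $y$ has a zero on both sides. Hence the only maximal runs of two or more ones in $y$ are the interiors of markers, and the length of the run identifies the marker. It follows that $\nu_q$ is aligned with the copy of the same marker in some frame of $y$, say frame $j_q$. Its position in $y$ then exceeds its position in $G(f_i)$ by exactly $(j_q-1)P$. Any two of these displacements differ by at most the number of insertions and deletions, which is less than $P$. So all the $j_q$ are equal, and we define $\pi(i)$ to be their common value.

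For $q\in[k]$, the alignment turns the part of $G(f_i)$ strictly between $\nu_{q-1}$ and $\nu_q$ into the corresponding part of $G(g_{\pi(i)})$. If $f_i(q)\ne g_{\pi(i)}(q)$, these parts are different strings, so an operation is spent there. The parts are disjoint for different $q$. Hence $\ED(G(f_i),y_i)\ge\Delta(f_i,g_{\pi(i)})$.

Finally, $y_i$ contains the images of $\nu_0$ and $\nu_1$, and so it contains the first data bit of frame $\pi(i)$. The substrings $y_i$ are disjoint and appear in order, so $\pi$ is strictly increasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Choose $R\ge3P/\eta$, and define
\[
S_v:=G(F_v(0))\,G(F_v(1))\cdots G(F_v(M-1)).
\]
By Claims \ref{clm:frames} and \ref{clm:vectors}, each of the $M$ frames of $S_u$ contributes at least $\rho(u,v)$ to $\ED(S_u,S_v)$. This is the lower bound.

For the upper bound, assume that $u\ne v$, and let $e_j=\{u,v\}$. Delete the last $R^j$ frames of $S_u$ and the first $R^j$ frames of $S_v$. This costs $2PR^j\le2PM/R$. In what remains, $G(F_u(t))$ stands opposite $G(F_v(t+R^j))$, and we use substitutions only. At most $M/R$ values of $t$ have digit $j$ equal to $R-1$, and each of them costs at most $P$. By Claim \ref{clm:vectors}, every other value costs $\rho(u,v)$. The total is at most $M(\rho(u,v)+3P/R)$.
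\end{proof}

\subsection{Embedding a sum of copies}

When the strings $S_v$ are concatenated, an alignment may match blocks in different positions. To prevent this we label the positions by a string with the self-matching property of \cite{HS17}. We include the short existence proof.

\begin{lem}[cf.\ \cite{HS17}]\label{lem:sync}
Let $\beta\in(0,1)$ and $Q:=\lceil8/\beta^2\rceil$. For every $\ell$ there is $s\in[Q]^\ell$ with the following property: if $i_1<\cdots<i_r$ and $j_1<\cdots<j_r$ satisfy $i_q\ne j_q$ and $s(i_q)=s(j_q)$ for all $q$, then $r<\beta\ell$. Such a string can be found in time $Q^\ell\cdot\poly(\ell)$.
\end{lem}

\begin{proof}
Let $r=\lceil\beta\ell\rceil$, fix two increasing sequences with $i_q\ne j_q$ for all $q$, and reveal a uniformly random $s$ from left to right. The numbers $\max\{i_q,j_q\}$ are distinct, so each of the $r$ equalities is decided by a fresh symbol. All of them hold with probability $Q^{-r}$. There are at most $\binom\ell r^2\le(e/\beta)^{2r}<Q^r$ pairs of sequences, so a good string exists. To find one, try all strings and check each by dynamic programming.
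\end{proof}

\begin{lem}\label{lem:sum}
Let $(V,\rho)$, $K$, and $\eta$ be as in Theorem \ref{thm:universal}, and let $Q:=\lceil32K^2/\eta^2\rceil$. There are integers $M,D\ge1$ such that for every $\ell$ there is an injective map $\Enc:V^\ell\to\{0,1\}^{D\ell}$ satisfying
\[
\left|\frac{\ED(\Enc(u),\Enc(v))}{M\ell}-\frac1\ell\sum_{i=1}^\ell\rho(u(i),v(i))\right|\le\eta\qquad\text{for all }u,v\in V^\ell.
\]
For fixed $V$ and $\eta$, the map is computable in time $\poly(\ell)$, after preprocessing in time $Q^\ell\cdot\poly(\ell)$.
\end{lem}

\begin{proof}
Take $s$ from Lemma \ref{lem:sync} with $\beta=\eta/(2K)$. Give $V\times[Q]$ the distance
\[
\rho'\big((x,q),(x',q')\big):=\max\{\rho(x,x'),\ K\cdot\mathbf 1[q\ne q']\}.
\]
This is a maximum of two pseudometrics and it separates points, so it is a metric with values in $\{0,\ldots,K\}$. Apply the construction of Section \ref{sec:universal} to it, and set
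\[
\Enc(u):=S_{(u(1),s(1))}\cdots S_{(u(\ell),s(\ell))}.
\]
This string consists of $\ell$ \emph{blocks} of $M$ frames each. Aligning block $i$ with block $i$ gives the required upper bound on the edit distance.

For the lower bound, apply Claim \ref{clm:frames} to $\Enc(u)$ and $\Enc(v)$. Call a frame in block $i$ of $\Enc(u)$ \emph{stray} if it belongs to $I$ and $\pi$ sends it to a block $j\ne i$ with $s(j)=s(i)$. Every other frame in block $i$ contributes at least $\rho(u(i),v(i))$ to the bound of the claim. Indeed, a frame outside $I$ contributes $K$. By Claim \ref{clm:vectors}, a frame sent to a block with a different label contributes at least $K$, and a frame sent to block $i$ contributes at least $\rho(u(i),v(i))$.

It remains to count the stray frames. Form a bipartite graph on two copies of $[\ell]$, with an edge $(i,j)$ whenever a stray frame of block $i$ is sent to block $j$. Take a maximal matching in this graph. Since $\pi$ is increasing, sorting the matching by $i$ also sorts it by $j$. So it has fewer than $\beta\ell$ edges, by Lemma \ref{lem:sync}. By maximality, every stray frame lies in a matched block or is sent to a matched block. As $\pi$ is injective, there are at most $2\beta\ell M$ stray frames. Therefore
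\[
\ED(\Enc(u),\Enc(v))\ge M\sum_i\rho(u(i),v(i))-2\beta\ell MK=M\sum_i\rho(u(i),v(i))-\eta M\ell.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:edit}}\label{sec:edit-reduction}

Fix $\epsilon,\gamma\in(0,1)$, and let $\eta:=\gamma/12$. By the IP assumption, there is $c$ such that IP in dimension $c\log N$ has no $O(N^{2-\epsilon/2})$-time algorithm.

Let $h,C_0$ be the constants of Lemma \ref{lem:hitter} for $\eta$, and let $Q$ be the constant of Lemma \ref{lem:sum} for $\eta$ and $K=3$. These three constants depend only on $\gamma$. In Theorem \ref{thm:ma}, both $L$ and $n$ are $O((d/T)\log^3T)$, where $d\le2c\log N$ is the dimension after padding. So we may fix a constant $T$ for which
\begin{equation}\label{eq:budget}
L+C_0n\log Q\le(\epsilon/4)\log N
\end{equation}
for all large $N$. Let $\ell\le C_0n$ be the number of tuples given by Lemma \ref{lem:hitter}.

\paragraph{The reduction:}
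Let $V$ be the disjoint union of the two \emph{sides}
\[
V_A:=\big(\{0,1\}^{w\times T}\times\{0,\ldots,T\}^{w\times w}\big)^h,\qquad V_B:=\big(\{0,1\}^{w\times T}\big)^h.
\]
Say that $((x_q,z_q))_{q\in[h]}\in V_A$ and $(y_q)_{q\in[h]}\in V_B$ are \emph{compatible} if $x_qy_q^\top=z_q$ for all $q$. Let $\rho$ be $2$ between distinct points on the same side. Between points on opposite sides, let it be $1$ if they are compatible and $3$ otherwise.

This is a metric. Any two steps have total length at least $2$. Two steps that end on the opposite side include a step within a side, and so have total length at least $3$. The space $(V,\rho)$ does not depend on $N$. Let $M,D,\Enc$ be given for it by Lemma \ref{lem:sum}.

Let $A,B,\sigma$ be an instance of IP, and fix a valid message $m$. For $a\in A$ and $b\in B$ define $u_a,v_b\in V^\ell$ as follows. If the $i$-th tuple is $(r_1,\ldots,r_h)$, then
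\[
u_a(i):=\big((a_{r_q},m_{r_q})\big)_{q\in[h]},\qquad v_b(i):=(b_{r_q})_{q\in[h]}.
\]
The instance for $m$ consists of $A_m:=\{\Enc(u_a):a\in A\}$ and $B_m:=\{\Enc(v_b):b\in B\}$. By the distance property of Theorem \ref{thm:ma} and Lemma \ref{lem:hitter}, both sets have size $N$. Their strings have length $D\ell\le C\log N$ for a constant $C$.

\paragraph{Correctness:}
If $(a,b)$ is a solution, then for some valid $m$ the points $u_a(i)$ and $v_b(i)$ are compatible for all $i$. By Lemma \ref{lem:sum},
\[
\ED(\Enc(u_a),\Enc(v_b))\le(1+\eta)M\ell.
\]
If $(a,b)$ is not a solution, then by soundness and Lemma \ref{lem:hitter}, for every valid $m$ these points are compatible for at most $\eta\ell$ positions $i$. The average of $\rho(u_a(i),v_b(i))$ is then at least $3-2\eta$, and so
\[
\ED(\Enc(u_a),\Enc(v_b))\ge(3-3\eta)M\ell.
\]
Since $(3-\gamma)(1+\eta)<3-3\eta$, a solution exists if and only if, for some valid $m$, a $(3-\gamma)$-approximation to the instance for $m$ is less than $(3-3\eta)M\ell$.

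\paragraph{Running time:}
By \eqref{eq:budget}, there are at most $N^{\epsilon/4}$ messages, and the preprocessing for $\Enc$ takes time $N^{\epsilon/4}\polylog N$. Each instance is built in time $N\polylog N$. An $O(N^{2-\epsilon})$-time $(3-\gamma)$-approximation would therefore solve IP in time $O(N^{2-\epsilon/2})$, contrary to the choice of $c$. This proves Theorem \ref{thm:edit}.

\section{Applications}\label{sec:apps}

We end with some consequences of the two reductions.

\paragraph{Hamming and $\ell_p$ distances.}
Theorem \ref{thm:euclid} extends to the following problems.

\begin{cor}
The conclusion of Theorem \ref{thm:euclid} holds for both CP and FP, in the Hamming distance and in the $\ell_p$ distance for every fixed $p>0$. The constant hidden in $\delta$ depends on $p$.
\end{cor}

\begin{proof}
For CP in the Hamming distance, use \eqref{eq:gap}. For FP, complement every vector $b^m$. This replaces $\Delta$ by $d'-\Delta$ and keeps the additive gap $n/100=d'/(900T^2w^2)$. On binary vectors the $\ell_p$ distance is $\Delta^{1/p}$.
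\end{proof}

\paragraph{Furthest pair and monochromatic problems in edit distance.}
Lemma \ref{lem:sum} applies to any finite metric with integer distances, so each of these problems needs only a suitable choice of $\rho$.

\begin{cor}\label{cor:variants}
Suppose that the IP assumption holds. For all $\epsilon,\gamma\in(0,1)$ there is $C$ such that, in edit distance on binary strings of length at most $C\log N$, none of the following can be computed in time $O(N^{2-\epsilon})$:
\begin{enumerate}
\item a $(3-\gamma)$-approximation to FP;
\item a $(2-\gamma)$-approximation to monochromatic FP;
\item a $(2-\gamma)$-approximation to monochromatic CP.
\end{enumerate}
\end{cor}

\begin{proof}
Follow Section \ref{sec:edit-reduction}, using the single set $A_m\cup B_m$ for the monochromatic problems. Measure edit distances in units of $M\ell$. Each bound below for a solution holds for some valid $m$, and each of the other bounds holds for all valid $m$.

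For the first item, exchange the values $1$ and $3$ in $\rho$. It remains a metric, for the same reason as before. A solution has distance at least $3-\eta$, and a non-solution has distance at most $1+3\eta$.

For the second item, let $\rho$ be $2$ on compatible pairs and $1$ on all other pairs of distinct points. A solution has distance at least $2-\eta$. Every other pair of strings, including pairs within $A_m$ or $B_m$, has distance at most $1+2\eta$.

For the third item, keep the original $\rho$. If $a\ne a'$, then $u_a$ and $u_{a'}$ differ in at least $(1-\eta)\ell$ positions, by the distance property of Theorem \ref{thm:ma} and Lemma \ref{lem:hitter}. So distinct strings of $A_m$ are at distance at least $2-3\eta$, and the same holds in $B_m$. A non-solution has distance at least $3-3\eta$, and a solution has distance between $1-\eta$ and $1+\eta$.

As $\eta=\gamma/12$, the ratio between the bounds exceeds $3-\gamma$ in the first case and $2-\gamma$ in the other two.
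\end{proof}

The first two items are tight. Fix any $a_0\in A$ and $b_0\in B$. Since $\ED(a,b)\le\ED(a,b_0)+\ED(b_0,a_0)+\ED(a_0,b)$, the furthest pair of $A\times B$ that involves $a_0$ or $b_0$ gives a $3$-approximation. In a single set, the point furthest from any fixed point gives a $2$-approximation. Each algorithm makes $O(N)$ distance computations. For comparison with the third item, the known near-quadratic lower bound for monochromatic Euclidean CP applies to the factor $1+o(1)$ \cite{KM19}.

\paragraph{Data structure setting.}
The usual splitting argument (see, e.g., \cite{ARW17,Rub18}) gives a lower bound for nearest neighbor search.

\begin{cor}
Suppose that the IP assumption holds. For all $\epsilon,\gamma\in(0,1)$ and $r\ge1$ there is $C$ with the following property. No data structure for $N$ binary strings of length at most $C\log N$, built in time $O(N^r)$, can $(3-\gamma)$-approximate the edit distance from a query to its nearest neighbor in time $O(N^{1-\epsilon})$.
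\end{cor}

\begin{proof}
Let $C'$ be the constant of Theorem \ref{thm:edit} for $\epsilon/(3r)$ and $\gamma$, and put $C:=2rC'$. Given an instance $A,B$ of CP with strings of length at most $C'\log N$, cover $A$ by $O(N/N')$ sets of size $N':=\lceil N^{1/(2r)}\rceil$. The strings have length at most $C\log N'$. Build the data structure for each of these sets, and query it with every string of $B$. The smallest answer is a $(3-\gamma)$-approximation to CP. The total time is $(N^{3/2}+N^{2-\epsilon/(2r)})\polylog N$, which contradicts Theorem \ref{thm:edit}.
\end{proof}

\end{document}
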